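\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\setlist[enumerate]{leftmargin=2.4em}
\setlist[itemize]{leftmargin=1.8em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\FF}{\mathfrak F}
\newcommand{\EE}{\mathfrak E}
\newcommand{\XX}{\mathfrak X}
\newcommand{\LL}{\mathfrak L}
\newcommand{\VV}{\mathcal V}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Formation of solitons from arbitrary vortex dipoles, quadrupoles and rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the incompressible Euler equations with one-signed vorticity in the half-plane, in the quadrant (odd-odd symmetry), or in the axisymmetric class without swirl. The data are not assumed to be close to any known solution. We prove that every such flow resolves, along a sequence of times, into solitons: recurrent solutions which travel with a positive mean speed and whose support has bounded diameter for all time. The velocity converges strongly, so the solitons carry all of the energy. The waiting time for an approximate resolution depends only on the accuracy and on the size of the data, and a resolution into a slightly larger class holds at most times. As a consequence, every limit of the self-similarly rescaled energy density is a sum of Dirac masses at positive velocities. We also obtain a resolution for planar flows with no sign or symmetry, including Navier--Stokes flows of small viscosity. The proofs combine a time evolution on the space of profile decompositions with ergodic theory and an escape argument for fluid particles.
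\end{abstract}

\maketitle

\section{Introduction}

In simulations of nearly inviscid planar flow, a disordered vorticity field organizes itself into isolated vortices and dipoles, with weak filaments between them \cite{McW}. Axisymmetric vorticity rolls up into rings in a similar way. One would like to deduce this behavior from the equations, for general initial data.

Most of the rigorous theory starts after the structures have formed. Dipoles and rings which maximize the kinetic energy are orbitally stable \cite{BNL,AC,Choi}. Choi--Jeong--Yao \cite{CJY} added dynamical information to the variational method and proved stability of vortex quadrupoles, for which there is no maximizer. Later results cover trains of Lamb dipoles \cite{AJY} and perturbations of both signs \cite{ACJQ}. In each case the initial vorticity is already close to the structure that is observed later.

This paper concerns the formation of the structures. We keep the symmetry and sign conditions of \cite{CJY}, remove all closeness assumptions, and show that the whole kinetic energy of the flow gathers into localized traveling vortices which leave no wake.

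\subsection{Main results}
We write the Euler equations as
\begin{equation}\label{euler}
\partial_tq+u\cdot\nabla q=0,\qquad u=u[q],\qquad x\in\R^d,
\end{equation}
where $u[q]$ is given by the Biot--Savart law. For $d=2$, the scalar $q$ is the vorticity, and we set $\e=e_1$, $w=|x_2|$ and $G=\R^2$. For $d=3$, it is a function of $r=(x_1^2+x_2^2)^{1/2}$ and $x_3$, the vorticity is $q(x)(-x_2,x_1,0)$, and we set $\e=e_3$, $w=r^2/2$ and $G=\R e_3$. Thus $G$ is the group of translations preserving the class of solutions. We put $z=x\cdot\e$.

The \emph{size} of $q$ is $\nrm q_{L^\infty}+\nrm q_{L^1}+\nrm{wq}_{L^1}$. We consider three types of functions of finite size:
\begin{enumerate}
\item[(H)] dipoles: $d=2$, $q$ is odd in $x_2$, and $q\ge0$ in $D=\R^2_+=\{x_2>0\}$;
\item[(Q)] quadrupoles: $d=2$, $q$ is odd in $x_1$ and in $x_2$, and $q\ge0$ in $D=Q=\{x_1,x_2>0\}$;
\item[(R)] rings: $d=3$ and $q\ge0$ in $D=\R^3$.
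\end{enumerate}
A \emph{flow} of one of these types is the unique global solution with such initial data \cite{Y,UY}; in case (R) we take the data compactly supported. Its circulation, impulse and energy are
\[
m[q]=\int_Dq\,dx,\qquad P[q]=\int_Dwq\,dx,\qquad E[q]=\frac12\int_D|u|^2dx .
\]
They are conserved, except that $P$ decreases in case (Q). In particular the size does not increase.

Next we describe the limiting objects. Let $\Omega\ne0$ be a solution of \eqref{euler} for all $t\in\R$, bounded in $L^1\cap L^\infty$ (and with $w\Omega$ bounded in $L^1$ if $d=3$). Let $X(t,x)$ be its particle trajectories. We call $\Omega$ a \emph{coherent vortex} with velocity $V\in\R^d$ if:
\begin{enumerate}
\item[(C1)] $X(t,x)/t\to V$ as $t\to\pm\infty$, for almost every $x$ with $\Omega(0,x)\neq0$;
\item[(C2)] for each $\eps>0$, the set of $t$ with $\inf_{g\in G}\nrm{\Omega(t,\cdot+g)-\Omega(0)}_{L^1}<\eps$ has positive lower density in $(0,\infty)$ and in $(-\infty,0)$.
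\end{enumerate}
It is \emph{compact} if $\{\Omega(t)\}_{t\in\R}$ is precompact in $L^1$ up to translations in $G$. A \emph{soliton} is a compact coherent vortex with
\[
V\ne0\qquad\text{and}\qquad\sup_{t\in\R}\operatorname{diam}\supp\Omega(t)<\infty .
\]
The Lamb dipole, Hill's vortex and periodically leapfrogging pairs are solitons. Given a flow of type (H) or (Q), we call $\Omega$ \emph{admissible} if it is of type (H). Given a flow of type (R), we call $\Omega$ admissible if it is of type (R). We will see that an admissible coherent vortex has compact support at each time, and that its velocity is a positive multiple of $\e$.

Our first result is the resolution of an arbitrary flow into solitons. Here and below $U_j=u[\Omega_j]$, and a limit $N\to J$ means $N=J$ when $J$ is finite.

\begin{theorem}\label{thm1}
Let $q$ be a nonzero flow of type \textup{(H)}, \textup{(Q)} or \textup{(R)} and of size at most $M$. Let $I_n\subset[0,\infty)$ be any bounded intervals with $|I_n|\to\infty$. After passing to a subsequence, there are times $t_n\in I_n$ with $t_n\to\infty$, admissible solitons $(\Omega_j)_{j=1}^J$ with $1\le J\le\infty$, and positions $z_{j,n}\in\R$ with $|z_{j,n}-z_{k,n}|\to\infty$ for $j\ne k$, such that for every $T>0$
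\begin{equation}\label{res}
\lim_{N\to J}\limsup_{n\to\infty}\sup_{|s|\le T}\Big\Vert u(t_n+s)-\sum_{j\le N}U_j(s,\cdot-z_{j,n}\e)\Big\Vert_{(L^2\cap L^\infty)(D)}=0 .
\end{equation}
In case \textup{(Q)}, $z_{j,n}\to+\infty$. Moreover, with $V_j$ the velocity of $\Omega_j$ and $C$ an absolute constant,
\begin{equation}\label{sums}
\sum_jE[\Omega_j]=E[q],\quad \sum_jm[\Omega_j]\le m[q],\quad\sum_jP[\Omega_j]\le P[q(0)],\quad\sum_j|V_j|^2\le CM^2 .
\end{equation}
\end{theorem}

Our second result says that this happens within a time independent of the data, and that a slightly weaker resolution holds most of the time. We say that $q$ is \emph{$(\eps,L)$-resolved at time $t$} into $\Omega_1,\dots,\Omega_N$ if $0\le N\le L$ and there are $R\in[1,L]$ and $z_j\in\R$ such that $|z_j-z_k|\ge R/\eps$ for $j\neq k$, each $\Omega_j(s)$ is supported in $B(0,R)$ for $0\le s\le1/\eps$, and
\[
\sup_{0\le s\le1/\eps}\Big\Vert u(t+s)-\sum_{j\le N}U_j(s,\cdot-z_j\e)\Big\Vert_{(L^2\cap L^\infty)(D)}<\eps .
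\]

\begin{theorem}\label{thm2}
For all $\eps,M>0$ there is $L=L(\eps,M)$ with the following property. Let $q$ be a flow of type \textup{(H)}, \textup{(Q)} or \textup{(R)} and of size at most $M$, and let $I\subset[0,\infty)$ be a bounded interval with $|I|\ge L$. Then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item at some $t\in I$, $q$ is $(\eps,L)$-resolved into admissible solitons of size at most $M$;
\item at every $t\in I$ outside a set of measure at most $\eps|I|$, $q$ is $(\eps,L)$-resolved into admissible coherent vortices of size at most $M$.
\end{enumerate}
\end{theorem}

The resolution has a consequence in which no times are excluded. Let $\mathcal E_t$ be the image of the measure $\frac12|u(t,x)|^2\mathbf 1_Ddx$ under $x\mapsto x/t$. It describes how the energy is distributed among asymptotic velocities.

\begin{theorem}\label{thm3}
For every flow of type \textup{(H)}, \textup{(Q)} or \textup{(R)},
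\begin{equation}\label{escape}
\lim_{\kappa\downarrow0}\limsup_{t\to\infty}\int_{D\cap\{z<\kappa t\}}|u(t,x)|^2dx=0 .
\end{equation}
Every sequence $t_n\to\infty$ has a subsequence along which $\mathcal E_{t_n}$ converges weakly to a finite or countable sum $\sum_jE_j\delta_{\alpha_j\e}$ with all $\alpha_j>0$ and $\sum_jE_j=E[q]$.
\end{theorem}

Finally, much of this survives in the plane without any sign or symmetry, and in the presence of a small viscosity.

\begin{theorem}\label{thm4}
Let $q_n$ solve $\partial_tq_n+u_n\cdot\nabla q_n=\nu_n\Delta q_n$, $u_n=u[q_n]$, on $[0,\infty)\times\R^2$. Assume $0\le\nu_n\to0$ and $\nrm{q_n(0)}_{L^1}+\nrm{q_n(0)}_{L^\infty}\le M$. Let $I_n\subset[0,\infty)$ be bounded intervals with $|I_n|\to\infty$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Along a subsequence, there are $t_n\in I_n$, compact coherent vortices $(\Omega_j)_{j=1}^J$ of the Euler equations with $0\le J\le\infty$, and $g_{j,n}\in\R^2$ with $|g_{j,n}-g_{k,n}|\to\infty$ for $j\neq k$, such that for all $T>0$
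\[
\lim_{N\to J}\limsup_{n\to\infty}\sup_{|s|\le T}\Big\Vert u_n(t_n+s)-\sum_{j\le N}U_j(s,\cdot-g_{j,n})\Big\Vert_{L^\infty}=0 .
\]
\item Let $\eps>0$ and let $F_n\subset I_n$ be measurable with $|F_n|\ge\eps|I_n|$. Then \textup{(a)} holds with $t_n\in F_n$ and with coherent vortices which need not be compact. If also $\nu_n|I_n|\ge\eps$, the times can be chosen so that the vorticity itself resolves:
\begin{equation}\label{enst}
\lim_{N\to J}\limsup_{n\to\infty}\Big\Vert q_n(t_n)-\sum_{j\le N}\Omega_j(0,\cdot-g_{j,n})\Big\Vert_{L^2}=0 .
\end{equation}
\item A planar coherent vortex either has $V=0$, or has zero total circulation and compact support at each time.
\end{enumerate}
\end{theorem}

\subsection{Discussion}
To our knowledge, these are the first results on the formation of traveling vortices from arbitrary data in these classes. We compare them with the closest earlier work.

\begin{itemize}
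\item Iftimie \cite{I} and Iftimie--Sideris--Gamblin \cite{ISG} proved that the center of mass of a flow of type (H) or (Q) moves to the right at a linear rate. So a part of the vorticity escapes. By \eqref{escape} all of the energy escapes at a linear rate, and Theorems \ref{thm1} and \ref{thm2} identify what carries it.

\item Iftimie--Lopes Filho--Nussenzveig Lopes \cite{ILN} proposed a description of half-plane flows by soliton-like states. They proved that \emph{if} $t^2q(t,tx)$ converges weakly as $t\to\infty$, then the limit is a sum of Dirac masses. Theorem \ref{thm3} is an unconditional counterpart for the energy. Theorem \ref{thm1} is also unconditional, and it describes the flow at the original scale, where the soliton-like states are actual solutions.

\item Min \cite{Min} analyzed the approach of two Lamb dipoles in a symmetric head-on collision, and showed that the solution does not converge to an outgoing Lamb dipole in $L^1$. After exchanging the axes this is a flow of type (Q), so Theorems \ref{thm1}--\ref{thm3} describe the outcome of the collision.

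\item In a bounded domain, \v Sver\'ak \cite{Sv} showed that the weak $\omega$-limit set of every solution contains a precompact orbit; see also \cite{DD}. For dispersive equations there are Tao's compact attractor \cite{Tao}, the compact profiles of Duyckaerts--Kenig--Merle \cite{DKM}, and the resolution along a sequence of times in \cite{DJKM}. In our setting there is no dispersion, and countably many vortices have to be made compact at the same times.
\end{itemize}

In Theorem \ref{thm1}, solitons cannot be replaced by traveling waves. Indeed, the leapfrogging patches of Hassainia--Hmidi--Masmoudi \cite{HHM} form a flow of type (H) which is periodic and not rigid in a moving frame. Its only profiles are its own translates in space and time. See \cite{GHH} for leapfrogging rings.

We also state what is not proved. We do not know whether \eqref{res} holds along every sequence of times, or whether the convergence assumed in \cite{ILN} always holds. The number $L(\eps,M)$ comes from compactness and is not explicit. In Theorem \ref{thm4} the family of vortices may be empty.

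\subsection{Overview of the proof strategy}
At a late time, the solution splits into profiles which are far from each other and a remainder whose velocity is small. Each profile solves \eqref{euler}, but at an arbitrary time it may be in the process of shedding vorticity or breaking apart. The task is to find times at which no profile does so.

\medskip\noindent\textbf{A dynamical system of configurations.}
We record the whole family of profiles, up to independent translations, as one point of a compact space on which the Euler evolution acts continuously. This is a space-time version of the compactification of Mukherjee--Varadhan \cite{MV}, which builds on Lions \cite{Lions}. Its use for time averages follows an idea of Bates--Chatterjee \cite{BC} for directed polymers. In the limit system, vorticity which has gone to infinity cannot return. An invariant measure therefore sees only profiles which lose nothing, and the ergodic theorem shows that they are coherent.

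\medskip\noindent\textbf{Compactness of all profiles at once.}
The quantity $\sum_j(\nrm{\Omega_j}_{L^1}+\nrm{\Omega_j}_{L^2}^2)^2$ is conserved and lower semicontinuous. It drops in the limit when any one profile splits, sheds vorticity or mixes. So at a minimizer every profile is compact. This is a many-profile form of the minimization in \cite{Sv,DKM}.

\medskip\noindent\textbf{Drift and escape.}
The sign condition forces every profile to move forward, as in \cite{I,ISG}. A particle far from a moving vortex is slow and is left behind, forward or backward in time. This is the mechanism behind filamentation in \cite{CJ,AJY}. We use it in the opposite direction: a coherent vortex loses no particles, so it has no vorticity far from its center. Finally, the bound on the impulse turns a small remainder in $L^\infty$ into a small remainder in energy.

\subsection{Organization of the paper}
Section \ref{s2} constructs the space of configurations, and Section \ref{s3} selects the times. Neither uses a sign condition. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{s4}, Theorem \ref{thm3} in Section \ref{s5}, and Theorem \ref{thm4} in Section \ref{s6}.

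\section{Profiles and configurations}\label{s2}

\subsection{Notations and the velocity field}
Let $\pi$ be the orthogonal projection onto $G$. Set
\[
\nrm q_*=\nrm q_{L^\infty}+\nrm q_{L^1}\quad(d=2),\qquad \nrm q_*=\nrm q_{L^\infty}+\nrm{(1+w)q}_{L^1}\quad(d=3).
\]
Fix $M$ and let $\mathcal B=\{\nrm q_*\le M\}$, where the functions are axisymmetric if $d=3$. With the weak-$*$ topology of $L^\infty$, the set $\mathcal B$ is compact and metrizable. We use the estimates
\begin{equation}\label{FS}
\nrm{u[q]}_{L^\infty}\le C\nrm q_{L^1}^{1/2}\nrm q_{L^\infty}^{1/2}\ \ (d=2),\qquad
\nrm{u[q]}_{L^\infty}\le C\nrm{wq}_{L^1}^{1/4}\nrm q_{L^1}^{1/4}\nrm q_{L^\infty}^{1/2}\ \ (d=3).
\end{equation}
The first is classical and the second is due to Feng--\v Sver\'ak \cite{FS}. Thus $|u[q]|\le A:=CM$ on $\mathcal B$.

\begin{lemma}\label{vel}
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $q_n\to q$ in $\mathcal B$, then $u[q_n]\to u[q]$ locally uniformly.
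\item For each $\eta>0$ there are $K,\delta>0$ such that, for all $q\in\mathcal B$, we have $|u[q](x)|\le\eta$ whenever $\int_{B(x,K)}|q|\le\delta$ or $|x-\pi x|\ge K$.
\item If $\nrm q_*+\nrm{wq}_{L^1}<\infty$, and $q$ is odd in $x_2$ when $d=2$, then
$\nrm{u[q]}_{L^2}^2\le\nrm{u[q]}_{L^\infty}\nrm{wq}_{L^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $\eta>0$ we find $K$ and a bounded continuous kernel $k(x,y)$, vanishing unless $|x-y|\le K$ and $|x-\pi x|\le K$, such that
\[
\Big\Vert u[q]-\int k(\cdot,y)q(y)\,dy\Big\Vert_{L^\infty}\le\frac\eta2\qquad\text{for all }q\in\mathcal B.
\]
This gives (a) and (b). For $d=2$, cut off the Biot--Savart kernel where $|x-y|$ is very small or very large. For $d=3$, first cut off $q$ at $r\sim\rho$. The outer part has $L^1$ norm at most $2M\rho^{-2}$, so its velocity is $O(M\rho^{-1/2})$ by \eqref{FS}. The inner part has vorticity at most $2\rho|q|$, and we cut off the kernel, which is $O(|x-y|^{-2})$, as before.

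For (c), suppose first that $q$ has compact support. Then $\int|u|^2=\int\psi q$, where $\psi$ is the stream function (the Stokes stream function if $d=3$). Since $\psi$ vanishes on the line $\R\e$, we have $|\psi|\le w\nrm u_{L^\infty}$. The general case follows by truncation, \eqref{FS} and Fatou's lemma.
\end{proof}

By \eqref{FS}, convergence in $L^1$ within $\mathcal B$ implies uniform convergence of the velocities.

Let $\FF$ be the set of maps $q:\R\to\mathcal B$ such that
\[
\Big|\int(q(t)-q(s))\varphi\,dx\Big|\le\Lambda|t-s|\nrm\varphi_{C^2}\qquad\text{for all }\varphi\in C_c^\infty,
\]
where $\Lambda=C(M+M^2)$ with a large absolute constant $C$. With the topology of locally uniform convergence in time, $\FF$ is compact and metrizable by the Arzel\`a--Ascoli theorem. The translations
\[
(\tau_gq)(t,x)=q(t,x+g)\quad(g\in G),\qquad(\theta_sq)(t)=q(t+s)\quad(s\in\R)
\]
act continuously on $\FF$. Let $\EE\subset\FF$ be the set of weak solutions of \eqref{euler}. It is invariant under $\tau$ and $\theta$, and it is closed by Lemma \ref{vel}(a). Every flow of size at most $M$ belongs to $\EE$.

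For $\Omega\in\EE$, the velocity is bounded and divergence free. Locally in space and uniformly in time, it is log-Lipschitz and lies in $W^{1,p}$ for $p<\infty$. Hence it has a unique measure-preserving flow $X_\Omega(t,x)$, which is continuous in $(\Omega,t,x)$. Bounded weak solutions of the transport equation with this velocity are unique \cite{DL}, so
\[
\Omega(t,X_\Omega(t,x))=\Omega(0,x).
\]
In particular $\Omega\in C(\R;L^1)$, and its $L^p$ norms are constant in time.

\subsection{Profile decomposition}

\begin{lemma}\label{prof}
Let $q_n\in\FF$. After passing to a subsequence, there are \emph{profiles} $(\Omega_j)_{j=1}^J$ in $\FF\setminus\{0\}$, with $0\le J\le\infty$, and $g_{j,n}\in G$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\tau_{g_{j,n}}q_n\to\Omega_j$, and $|g_{j,n}-g_{k,n}|\to\infty$ for $j\ne k$;
\item $\sum_j\nrm{\Omega_j(t)}_{L^p}^p\le\liminf_n\nrm{q_n(t)}_{L^p}^p$ for $p=1,2$ and all $t$;
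\item for each neighborhood $\mathcal U$ of $0$ in $\FF$ there are finite $N\le J$ and $R$ such that, for large $n$, we have $\tau_gq_n\in\mathcal U$ whenever $|g-g_{j,n}|\ge R$ for all $j\le N$;
\item if all the profiles belong to $\EE$, then for every $T$
\begin{equation}\label{linf}
\lim_{N\to J}\limsup_{n\to\infty}\sup_{|s|\le T}\Big\Vert u[q_n(s)]-\sum_{j\le N}U_j(s,\cdot-g_{j,n})\Big\Vert_{L^\infty}=0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Write $|\Omega|_\FF$ for the distance from $\Omega$ to $0$ in $\FF$. Suppose that $j-1$ profiles have been chosen. Let $a_j$ be the supremum of $|\Omega|_\FF$ over all subsequential limits $\Omega$ of sequences $\tau_{g_n}q_n$ with $|g_n-g_{k,n}|\to\infty$ for all $k<j$. If $a_j=0$, stop. Otherwise choose such a limit $\Omega_j$ with $|\Omega_j|_\FF\ge a_j/2$, and pass to the corresponding subsequence. A diagonal argument gives (a). Weak lower semicontinuity on the eventually disjoint balls $B(g_{j,n},R)$ gives (b).

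If $J=\infty$, then (b) shows that $\Omega_j(t)\to0$ in $L^1$ for every $t$. By compactness $\Omega_j\to0$ in $\FF$, so $a_j\to0$. In either case, given $\mathcal U$ we can choose $N$ with $\{|\Omega|_\FF\le a_{N+1}\}$ contained in the interior of $\mathcal U$. If (c) failed for every $R$, we would obtain a limit competing in the definition of $a_{N+1}$ and lying outside that interior. This proves (c).

For (d), fix $\eta>0$ and take $K$ from Lemma \ref{vel}(b). The set
\[
\mathcal U=\{q:\ |u[q(s)](x)|<\eta\text{ for }|s|\le T,\ \pi x=0,\ |x|\le K\}
\]
is a neighborhood of $0$. By (c), for all large finite $N\le J$ there is $R$ such that $|u[q_n(s)]|\le\eta$ outside $\bigcup_{j\le N}B(g_{j,n},R)$, for $|s|\le T$ and large $n$. Since $\Omega_j\in C(\R;L^1)$, Lemma \ref{vel}(b) shows that $U_j(s,x)\to0$ as $|x|\to\infty$, uniformly for $|s|\le T$. We enlarge $R$ so that $\sum_{j\le N}\sup_{|x|\ge R}|U_j(s,x)|\le\eta$ for $|s|\le T$. The difference in \eqref{linf} is then at most $2\eta$ outside the balls. Inside them it tends to $0$ by (a) and Lemma \ref{vel}(a).
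\end{proof}

\subsection{The space of configurations}
To $q\in\FF$ we associate the measure $\sigma_q$ on the locally compact space $\FF\setminus\{0\}$ given by
\[
\int f\,d\sigma_q=\int_Gf(\tau_gq)\,dg,\qquad f\in C_c(\FF\setminus\{0\}),
\]
with $f(0)=0$. A compact subset $\mathcal C$ of $\FF\setminus\{0\}$ is covered by finitely many sets of the form $\{q:|\int q(t_i)\varphi_i|>1\}$ with $\varphi_i\in C_c^\infty$. Hence
\[
\sigma_q(\mathcal C)\le\sum_i\int_G\int|q(t_i,x+g)||\varphi_i(x)|\,dx\,dg\le C_{\mathcal C}M .
\]
So the closure $\XX$ of $\{\sigma_q:q\in\FF\}$ in the vague topology is compact and metrizable. We call its elements \emph{configurations}. Push-forward by $\theta_s$ is a continuous flow on $\XX$, and $\theta_s\sigma_q=\sigma_{\theta_sq}$.

\begin{lemma}\label{conf}
In Lemma \ref{prof}, $\sigma_{q_n}\to\sum_j\sigma_{\Omega_j}$. In particular, every configuration is such a sum, with $\sum_j\nrm{\Omega_j(0)}_{L^1}\le M$.
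\end{lemma}

\begin{proof}
Let $0\le f\in C_c(\FF\setminus\{0\})$, and apply Lemma \ref{prof}(c) to the complement of $\supp f$. For all large $N$ and $R$, and then for large $n$,
\[
\int f\,d\sigma_{q_n}=\sum_{j\le N}\int_{|g|<R}f(\tau_g\tau_{g_{j,n}}q_n)\,dg\longrightarrow\sum_{j\le N}\int_{|g|<R}f(\tau_g\Omega_j)\,dg .
\]
Now let $R\to\infty$ and $N\to J$.
\end{proof}

Let $\XX_0$ be the closed invariant set of configurations supported in $\EE$. If $\sigma=\sum_j\sigma_{\Omega_j}\in\XX_0$, then every $\Omega_j$ lies in $\EE$. We say that $\sigma$ is \emph{coherent} if, in every such representation, all the $\Omega_j$ are coherent vortices.

\section{Selection of the times}\label{s3}

\subsection{Invariant measures and coherence}
We first fix a center. For $0\ne q\in L^1$, let $c(q)\in G$ be the unique point with
\[
\int\tanh\big((x-c(q))\cdot e_i\big)|q(x)|\,dx=0\qquad\text{for each coordinate vector }e_i\in G.
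\]
The map $c$ is continuous on $L^1\setminus\{0\}$, and $c(q(\cdot+g))=c(q)-g$. Thus $\hat q=q(\cdot+c(q))$ depends continuously on $q$ and does not change when $q$ is translated. It follows that (C2) and compactness can be tested on $\hat\Omega(t)$, with no further translation.

For $\Omega\in\EE\setminus\{0\}$ put $c_\Omega(t)=c(\Omega(t))$. Particles have speed at most $A$ and $\tanh$ is increasing, so each coordinate of $c_\Omega$ is $A$-Lipschitz. Let
\[
\Omega^c=\tau_{c_\Omega(0)}\Omega,\qquad\EE_c=\{\Omega\in\EE\setminus\{0\}:c_\Omega(0)=0\},\qquad\bar\theta_s\Omega=(\theta_s\Omega)^c .
\]
The map $\Omega\mapsto\Omega(0)\in L^1$ is Borel, because $L^1$ is separable and $\nrm{\Omega(0)-f}_{L^1}$ is lower semicontinuous for each $f\in L^1$. Hence $\bar\theta$ is a Borel flow on $\EE_c$.

Fix $0\le\chi\in C_c(G)$ with $\int_G\chi=1$. For a Borel function $H\ge0$ on $\EE_c$ and $\sigma=\sum_j\sigma_{\Omega_j}\in\XX_0$, we have
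\begin{equation}\label{palm}
\sum_jH(\Omega_j^c)=\int H(\Omega^c)\,\chi(c_\Omega(0))\,d\sigma(\Omega).
\end{equation}
So the left side is a Borel function of $\sigma$, independent of the representation.

\begin{proposition}\label{erg}
If $\mu$ is a $\theta$-invariant probability measure on $\XX_0$, then $\mu$-almost every configuration is coherent.
\end{proposition}

\begin{proof}
Define a measure $\beta$ on $\EE_c$ by $\int H\,d\beta=\int\sum_jH(\Omega_j^c)\,d\mu$. By \eqref{palm}, it suffices to show that $\beta$-almost every $\Omega$ is coherent. Since $\theta_s\sigma=\sum_j\sigma_{\theta_s\Omega_j}$, the measure $\beta$ is $\bar\theta$-invariant. The measure $\beta'=\nrm{\Omega(0)}_{L^1}\beta$ is also invariant, has the same null sets, and has mass at most $M$.

\medskip\noindent\textbf{Step 1. Recurrence.}
Let $O$ belong to a countable base of open sets of $L^1$. By Birkhoff's theorem for $\beta'$, almost every $\Omega$ with $\Omega(0)\in O$ satisfies $\hat\Omega(s)\in O$ with positive frequency, as $s\to+\infty$ and as $s\to-\infty$. This gives (C2).

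\medskip\noindent\textbf{Step 2. Velocity of the center.}
On $\EE_c$ we have $c_\Omega(s+t)=c_\Omega(s)+c_{\bar\theta_s\Omega}(t)$, and $c_\Omega$ is uniformly Lipschitz. By Birkhoff's theorem, for almost every $\Omega$ the ratio $c_\Omega(s)/s$ has one limit $V(\Omega)$ as $s\to\pm\infty$.

\medskip\noindent\textbf{Step 3. Velocity of the particles.}
On $\EE_c\times\R^d$, consider the finite measure $\lambda=|\Omega(0,x)|\,dx\,d\beta(\Omega)$ and the flow
\[
\Theta_s(\Omega,x)=\big(\bar\theta_s\Omega,\ X_\Omega(s,x)-c_\Omega(s)\big).
\]
For fixed $\Omega$, the second component sends $|\Omega(0,x)|dx$ to $|\hat\Omega(s,x)|dx$. Hence $\Theta$ preserves $\lambda$. The function $b(\Omega,x)=u[\Omega(0)](x)$ is bounded, and $\partial_sX_\Omega(s,x)=b(\Theta_s(\Omega,x))$. So, $\lambda$-almost everywhere, $X_\Omega(s,x)/s$ has one limit as $s\to\pm\infty$. By Poincar\'e recurrence, $X_\Omega(s,x)-c_\Omega(s)$ is bounded along a sequence $s\to\infty$, again $\lambda$-almost everywhere. The limit therefore equals $V(\Omega)$, which gives (C1).
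\end{proof}

\subsection{Minimizing configurations and compactness}

\begin{proposition}\label{min}
Every nonempty closed invariant set $\LL\subset\XX_0$ contains a configuration such that, in every representation, all the profiles are compact coherent vortices.
\end{proposition}

\begin{proof}
For $\Omega\in\FF$ let
\[
\mathcal N(\Omega)=\int\big(|\Omega|+\Omega^2\big)(0,x)\,dx,\qquad\mathcal N_\chi(\Omega)=\int\chi(\pi x)\big(|\Omega|+\Omega^2\big)(0,x)\,dx .
\]
Both are nonnegative and lower semicontinuous. Hence $\Phi(\sigma)=\int\mathcal N\mathcal N_\chi\,d\sigma$ is vaguely lower semicontinuous on nonnegative Radon measures. Since $\int_G\mathcal N_\chi(\tau_g\Omega)\,dg=\mathcal N(\Omega)$, we have
\[
\Phi\Big(\sum_j\sigma_{\Omega_j}\Big)=\sum_j\mathcal N(\Omega_j)^2 .
\]
Thus $\Phi$ is finite and $\theta$-invariant on $\XX_0$. Its minimizers in $\LL$ form a nonempty compact invariant set. This set carries an invariant probability measure by the Krylov--Bogolyubov theorem. By Proposition \ref{erg}, there is a coherent minimizer $\sigma=\sum_j\sigma_{\Omega_j}$.

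Fix $j$ and a sequence $s_n\in\R$. Along a subsequence, $\theta_{s_n}\sigma\to\sigma'\in\LL$, and $\theta_{s_n}\Omega_j$ has a profile decomposition with profiles $\Omega'_k$. By Lemma \ref{conf},
\[
\theta_{s_n}(\sigma-\sigma_{\Omega_j})\to\sigma'-\sum_k\sigma_{\Omega_k'} .
\]
Minimality and lower semicontinuity give
\[
\Phi(\sigma)\le\Phi(\sigma')\le\Phi(\sigma)-\mathcal N(\Omega_j)^2+\sum_k\mathcal N(\Omega_k')^2 .
\]
On the other hand, $\sum_k\mathcal N(\Omega_k')\le\mathcal N(\Omega_j)$ by Lemma \ref{prof}(b). So there is exactly one profile $\Omega_1'$, and $\mathcal N(\Omega_1')=\mathcal N(\Omega_j)$. A sequence of translates of $\Omega_j(s_n)$ thus converges weakly to $\Omega_1'(0)$ with no loss of $L^1$ or $L^2$ norm. It converges strongly in $L^2$, and then in $L^1$ by Scheff\'e's lemma. Hence $\Omega_j$ is compact.
\end{proof}

\subsection{Back to the solutions}
Let $q_n\in\FF$, and let $I_n$ be bounded intervals with $|I_n|\to\infty$. We call times $t_n\in I_n$ \emph{interior} if $\dist(t_n,\partial I_n)\to\infty$.

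\begin{proposition}\label{select}
Assume that every subsequential limit of $\tau_{g_n}\theta_{t_n}q_n$, with $g_n\in G$ and interior $t_n$, belongs to $\EE$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Along a subsequence, there are interior times $t_n$ such that $\theta_{t_n}q_n$ has a profile decomposition consisting of compact coherent vortices.
\item Let $F_n\subset I_n$ be measurable with $\inf_n|F_n|/|I_n|>0$. Along a subsequence, there are interior times $t_n\in F_n$ such that $\theta_{t_n}q_n$ has a profile decomposition consisting of coherent vortices.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\sigma_n(t)=\theta_t\sigma_{q_n}$, and let $\LL$ be the intersection over $k$ of the closures of
\[
\{\sigma_n(t):\ n\ge k,\ t\in I_n,\ \dist(t,\partial I_n)\ge k\}.
\]
This is the set of subsequential limits of $\sigma_n(t_n)$ along interior times. It is nonempty, compact and invariant. It lies in $\XX_0$ by Lemma \ref{conf} and the hypothesis. For (a), take the configuration $\sigma\in\LL$ of Proposition \ref{min} and interior times with $\sigma_n(t_n)\to\sigma$. By Lemma \ref{conf}, any profile decomposition of a subsequence of $\theta_{t_n}q_n$ represents $\sigma$.

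For (b), let $F_n'$ consist of the points of $F_n$ at distance at least $|I_n|^{1/2}$ from $\partial I_n$. Along a subsequence,
\[
\frac1{|I_n|}\int_{I_n}\delta_{\sigma_n(t)}\,dt\to\mu,\qquad\frac1{|I_n|}\int_{F_n'}\delta_{\sigma_n(t)}\,dt\to\mu' .
\]
Here $\mu$ is an invariant probability measure on $\LL$, and $0\neq\mu'\le\mu$. By Proposition \ref{erg}, the support of $\mu'$ contains a coherent configuration. It is a subsequential limit of $\sigma_n(t_n)$ with $t_n\in F_n'$, and we conclude as in (a).
\end{proof}

\section{Resolution for dipoles, quadrupoles and rings}\label{s4}

\subsection{Drift and escape}
Define the drift
\[
\VV(q)=\int_{\R^d}u[q]\,|q|\,dx .
\]
It is invariant under translations in $G$, and continuous on $\mathcal B$ for the $L^1$ norm. The planar identities in the next lemma are those of \cite{I,ISG}.

\begin{lemma}\label{drift}
Let $q\neq0$. If $q$ is of type \textup{(H)} or \textup{(R)}, then $\VV(q)$ is a positive multiple of $\e$. If $q$ is of type \textup{(Q)}, then $\int_Qu_2q\,dx<0$.
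\end{lemma}

\begin{proof}
Write $\bar y=(y_1,-y_2)$ and $\tilde y=(-y_1,y_2)$. Insert the Biot--Savart law and discard the terms which are antisymmetric in $(x,y)$. In cases (H) and (Q) we obtain, respectively,
\begin{align*}
\VV(q)\cdot\e&=\frac1\pi\iint_{\R^2_+\times\R^2_+}\frac{x_2+y_2}{|x-\bar y|^2}\,q(x)q(y)\,dx\,dy>0,\\
\int_Qu_2q\,dx&=-\frac1{2\pi}\iint_{Q\times Q}(x_1+y_1)\Big(\frac1{|x-\tilde y|^2}-\frac1{|x+y|^2}\Big)q(x)q(y)\,dx\,dy<0 .
\end{align*}
In case (R), let $q$ first be smooth and compactly supported. We integrate by parts, using $rq=\partial_zu^r-\partial_ru^z$ and $\partial_zu^z=-\partial_ru^r-u^r/r$, to get
\[
\int u^zq\,dx=\pi\int_\R u^z(0,z)^2dz+2\pi\iint\frac{(u^r)^2}r\,dr\,dz .
\]
By approximation and Fatou's lemma, $\VV(q)\cdot\e\ge\pi\int u^z(0,z)^2dz$ for every $q$ of type (R). This is positive, because
\[
u^z(0,z)=\frac1{4\pi}\int\frac{y_1^2+y_2^2}{|y-ze_3|^3}\,q(y)\,dy>0 .
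\]
In cases (H) and (R), the other components of $\VV(q)$ vanish by symmetry.
\end{proof}

\begin{lemma}[Escape lemma]\label{esc}
Let $u$ be a continuous velocity field on $\R\times\R^d$, let $\mathbf n$ be a unit vector, and let $v,C_0>0$. Suppose that $|u(t,x)|>v/2$ implies
\[
|x|\le C_0+A|t|,\qquad x\cdot\mathbf n\ge vt-C_0\ \text{ if }t\ge0,\qquad x\cdot\mathbf n\le vt+C_0\ \text{ if }t\le0 .
\]
Then every trajectory with $|X(0)|>2C_0(1+A/v)$ has speed at most $v/2$ for all $t\ge0$, or for all $t\le0$.
\end{lemma}

\begin{proof}
By the symmetry $(t,x)\mapsto(-t,-x)$, we may assume $X(0)\cdot\mathbf n\le0$. Suppose that the speed exceeds $v/2$ at some $t\ge0$, and let $t_1$ be the infimum of such times. Then $vt_1-C_0\le X(t_1)\cdot\mathbf n\le vt_1/2$, so $t_1\le2C_0/v$. Hence
\[
|X(0)|\le C_0+At_1+vt_1/2\le2C_0(1+A/v).\qedhere
\]
\end{proof}

\subsection{The shape of a coherent vortex}

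\begin{proposition}\label{shape}
Let $\Omega\in\EE$ be a coherent vortex with velocity $V$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $V\ne0$, then $\Omega(t)$ has compact support for every $t$. If also $d=2$, then $\int\Omega\,dx=0$.
\item If $\Omega$ is of type \textup{(H)} or \textup{(R)}, then $V$ is a positive multiple of $\e$. If it is also compact, it is a soliton.
\item $\Omega$ is not of type \textup{(Q)}.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U=u[\Omega]$ and $a=\nrm{\Omega(0)}_{L^1}$. Since $\Omega$ is transported,
\begin{equation}\label{disp}
\int\big(X(t,x)-X(s,x)\big)|\Omega(0,x)|\,dx=\int_s^t\VV(\Omega(s'))\,ds' .
\end{equation}
By (C1) and dominated convergence,
\begin{equation}\label{mean}
aV=\lim_{t\to\infty}\frac1t\int_0^t\VV(\Omega(s))\,ds .
\end{equation}

\noindent\textbf{Proof of (a).}
For $d=2$ we have $\int U\Omega\,dx=0$ by antisymmetry of the kernel. The same computation with $\Omega$ in place of $|\Omega|$ then gives $V\int\Omega=0$.

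Now let $V\neq0$, $\mathbf n=V/|V|$ and $v=|V|/2$. Let $Y_k$ be the set of $x\in B(0,k)$ with $X(t,x)\cdot\mathbf n\ge vt-k$ for all $t\ge0$ and $X(t,x)\cdot\mathbf n\le vt+k$ for all $t\le0$. By (C1), the integral of $|\Omega(0)|$ outside $Y_k$ tends to $0$. Take $K,\delta$ from Lemma \ref{vel}(b) with $\eta=v/2$, and choose $k$ so that this integral is at most $\delta$. If $|U(t,x)|>v/2$, then $B(x,K)$ meets $X(t,Y_k)$. So Lemma \ref{esc} applies with $C_0=k+K$. Every particle outside a fixed ball therefore violates (C1), and $\Omega(0)$ vanishes almost everywhere outside this ball. Since $U$ is bounded, the support is compact at all times.

\medskip\noindent\textbf{Proof of (b).}
By Lemma \ref{drift}, $\VV(\Omega(t))$ is always a positive multiple of $\e$. By (C2) and continuity, $\VV(\Omega(t))\cdot\e\ge\frac12\VV(\Omega(0))\cdot\e$ on a set of positive lower density. So \eqref{mean} gives the first claim.

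Suppose that $\Omega$ is compact. By symmetry $c_\Omega(t)\in\R\e$. The $L^1$ closure of $\{\hat\Omega(t)\}$ is thus a compact set of nonzero functions with the same symmetry and sign as $\Omega$. The proof of Lemma \ref{drift} applies to them, so there is $v>0$ with $\VV(\Omega(t))\cdot\e\ge2va$ for all $t$. In particular $|V|\ge2v$. Compactness also gives, for each $\delta>0$, a radius $\rho$ with
\begin{equation}\label{tight}
\int_{|x-c_\Omega(t)|>\rho}|\Omega(t,x)|\,dx\le\delta\qquad\text{for all }t.
\end{equation}
Let $s<t$ and $\Delta=(c_\Omega(t)-c_\Omega(s))\cdot\e$, so that $|\Delta|\le A(t-s)$. Apart from a mass at most $2\delta$, the particles are within $\rho$ of the center at both times. Thus \eqref{disp} gives
\[
2va(t-s)\le a(\Delta+2\rho)+4\delta A(t-s).
\]
With $\delta=va/(4A)$, we conclude that $\Delta\ge v(t-s)-2\rho$.

By \eqref{tight} and Lemma \ref{vel}(b), there is $\rho'$ such that $\{|U(t)|>v/2\}\subset B(c_\Omega(t),\rho')$ for all $t$. Hence Lemma \ref{esc} applies to $\tau_{c_\Omega(t_0)}\theta_{t_0}\Omega$ for every $t_0$, with $\mathbf n=\e$ and the same constant $C_0=2\rho+\rho'$. As in (a), it follows that $\Omega(t_0)$ is supported in a ball about $c_\Omega(t_0)$ whose radius does not depend on $t_0$.

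\medskip\noindent\textbf{Proof of (c).}
For type (Q) we have $c_\Omega\equiv0$. So (C2) gives $t_k\to\infty$ with $\Omega(t_k)\to\Omega(0)$ in $L^1$, and Fatou's lemma gives $P[\Omega(0)]\le\liminf_kP[\Omega(t_k)]$. But $\frac d{dt}P=\int_QU_2\Omega<0$ by Lemma \ref{drift}, a contradiction.
\end{proof}

\subsection{Convergence in the energy norm}

\begin{lemma}\label{energy}
Let $q_n\in\FF$ be of one fixed type and of size at most $M$ for all $t\ge0$. Let $t_n\to\infty$, and suppose that $\theta_{t_n}q_n$ has a profile decomposition with profiles in $\EE$. After translating the profiles and passing to a subsequence, we may take $g_{j,n}=z_{j,n}\e$, and \eqref{linf} for $\theta_{t_n}q_n$ holds in $(L^2\cap L^\infty)(\R^d)$.

If the profiles are coherent, discard in case \textup{(Q)} those with $z_{j,n}\to-\infty$. The remaining ones are admissible and of size at most $M$, \eqref{res} holds with $u[q_n]$ in place of $u$, and $z_{j,n}\to+\infty$ in case \textup{(Q)}.
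\end{lemma}

\begin{proof}
Let $d=2$. If $|g_{j,n}\cdot e_2|\to\infty$ along a subsequence, the bound on $\nrm{wq_n}_{L^1}$ forces $\Omega_j=0$, which is excluded. So we may assume that these components converge, and absorb them into the profiles. In case (Q) we may likewise assume, for each $j$, that $z_{j,n}$ is zero or tends to $\pm\infty$.

Symmetries and signs pass to weak limits. In cases (H) and (R), the profiles have the same type as $q_n$. In case (Q), $\Omega_j$ is of type (H) if $z_{j,n}\to+\infty$, $-\Omega_j$ is of type (H) if $z_{j,n}\to-\infty$, and $\Omega_j$ is of type (Q) if $z_{j,n}=0$. By lower semicontinuity, each profile has size at most $M$, and $\sum_j\nrm{w\Omega_j(s)}_{L^1}\le M$. Hence the remainder
\[
r_{N,n}(s)=q_n(t_n+s)-\sum_{j\le N}\Omega_j(s,\cdot-z_{j,n}\e)
\]
satisfies $\nrm{wr_{N,n}(s)}_{L^1}\le2M$ when $t_n+s\ge0$. It is odd in $x_2$ if $d=2$. Lemma \ref{vel}(c) and \eqref{linf} now give the convergence in $L^2$.

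If the profiles are coherent, none is of type (Q), by Proposition \ref{shape}(c). In case (Q), the velocities of the discarded profiles tend to zero in $(L^2\cap L^\infty)(Q)$, uniformly for $|s|\le T$. This gives \eqref{res}.
\end{proof}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Proposition \ref{select}(a) with $q_n=q$, and then Lemma \ref{energy}. We obtain \eqref{res} with admissible compact coherent vortices. They are solitons by Proposition \ref{shape}(b).

Take $s=0$ in \eqref{res}. The cross terms in the $L^2$ norm vanish as $n\to\infty$, so conservation of energy gives $E[q]=\sum_jE[\Omega_j]$. In particular $J\ge1$. The inequalities for $m$ and $P$ follow from lower semicontinuity. Finally, by \eqref{FS},
\[
|V_j|^2\le\sup_t\nrm{U_j(t)}_{L^\infty}^2\le CM\big(m[\Omega_j]+P[\Omega_j]\big).
\]
Summing over $j$ completes the proof of \eqref{sums}.
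\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that (a) fails for arbitrarily large $L$. Then there are $L_n\to\infty$, flows $q_n$ of one type and of size at most $M$, and intervals with $|I_n|\ge L_n$ containing no time at which $q_n$ is $(\eps,L_n)$-resolved into admissible solitons of size at most $M$. Propositions \ref{select}(a) and \ref{shape}(b) and Lemma \ref{energy} give \eqref{res} along a subsequence of times $t_n\in I_n$, with such solitons. Take $T=1/\eps$, and fix $N$ so that the upper limit in \eqref{res} is less than $\eps$. Then fix $R\ge1$ so that $B(0,R)$ contains the supports of $\Omega_j(s)$ for $j\le N$ and $0\le s\le T$. For large $n$, the flow $q_n$ is $(\eps,L_n)$-resolved at time $t_n$, a contradiction.

For (b), let $F_n\subset I_n$ be the set of times at which the required resolution fails. It is relatively closed, since $u[q_n]$ is continuous in time with values in $L^2\cap L^\infty$. If $|F_n|>\eps|I_n|$, we obtain the same contradiction from Proposition \ref{select}(b). The supports are compact by Proposition \ref{shape}(a) and (b).
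\end{proof}

\section{Propagation of the energy}\label{s5}

For a velocity $u\in L^2\cap L^\infty$, let $p$ be the pressure, $-\Delta p=\sum_{i,k}\partial_i\partial_k(u_iu_k)$. Set $h[u]=|u|^2/2$ and $f[u]=(h+p)\,u\cdot\e$. By the Calder\'on--Zygmund inequality,
\begin{equation}\label{CZ}
\nrm{f[u]-f[u']}_{L^1}\le C\big(\nrm u_{L^3}+\nrm{u'}_{L^3}\big)^2\nrm{u-u'}_{L^3},\qquad\nrm{f[u]}_{L^1}\le C\nrm u_{L^\infty}\nrm u_{L^2}^2 .
\end{equation}
Our flows have locally bounded vorticity and are tangent to $\partial D$. They therefore satisfy the local energy identity
\begin{equation}\label{lei}
\frac d{dt}\int_D\gamma h\,dx=\int_D(h\,\partial_t\gamma+f\,\partial_z\gamma)\,dx
\end{equation}
for smooth bounded $\gamma(t,z)$ with bounded derivatives.

\subsection{The flux of a coherent vortex}
For an admissible coherent vortex $\Omega$ with velocity field $U$, let
\[
\mathcal J_S(\Omega)=\frac1S\int_0^S\int f[U(s)]\,dx\,ds .
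\]
The inner integral is over $\R^2_+$ or $\R^3$, as are the integrals in the next proof.

\begin{lemma}\label{flux}
We have $|\mathcal J_S(\Omega)|\le CA\,E[\Omega]$, and $\mathcal J_S(\Omega)\to|V|E[\Omega]$ as $S\to\infty$.
\end{lemma}

\begin{proof}
The bound follows from \eqref{CZ}. For $q$ of type (H) or (R) and of size at most $M$, the Biot--Savart law gives
\begin{equation}\label{decay}
|u[q](x)|\le CM\dist(x,\supp q)^{-2}.
\end{equation}
In case (H), this holds because the kernels at $y$ and $\bar y$ differ by $y_2/(\pi|x-y||x-\bar y|)$ in modulus.

Fix $\delta>0$, and split $\Omega(S)$ into its parts inside and outside $B(SV,\delta S)$. The outer part tends to $0$ in $L^1$ by (C1), so its velocity tends to $0$ in $L^2$ by \eqref{FS} and Lemma \ref{vel}(c). By \eqref{decay}, the velocity of the inner part tends to $0$ in $L^2$ outside $B(SV,2\delta S)$. So the energy at time $S$ concentrates in $B(SV,2\delta S)$.

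Choose a smooth bounded function $\zeta$ with $|\zeta'|\le1$ and $\zeta(y)=y$ for $|y|\le2A$. Since $V=|V|\e$ and $|V|\le A$, identity \eqref{lei} gives
\[
\frac1S\int_0^S\int\zeta'(z/S)f[U(s)]\,dx\,ds=\int\zeta(z/S)\big(h[U(S)]-h[U(0)]\big)dx\longrightarrow|V|E[\Omega].
\]
For $0\le s\le S$, the support of $\Omega(s)$ lies in $B(0,C_\Omega+AS)$. By \eqref{decay}, $U(s)\to0$ in $L^3(\{|z|>2AS\})$, uniformly in such $s$. As $h+p$ is bounded in $L^{3/2}$, the left side differs from $\mathcal J_S(\Omega)$ by $o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Suppose that \eqref{escape} fails. Then there are $\eps_0>0$ and $T_n\to\infty$ with
\[
\int_{D\cap\{z<T_n/n\}}h[u(T_n)]\,dx\ge\eps_0 .
\]
Let $\sigma(t)=\theta_t\sigma_q$. Passing to a subsequence, we may assume that $T_n^{-1}\int_0^{T_n}\delta_{\sigma(t)}dt$ converges to an invariant probability measure $\mu$ on $\XX_0$. By Proposition \ref{erg}, $\mu$-almost every configuration is coherent.

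\medskip\noindent\textbf{Step 1. A moving cutoff.}
Fix $\kappa,S>0$. Let $\gamma$ be smooth and nonincreasing, with $\gamma=1$ on $(-\infty,-\kappa/2]$, $\gamma=0$ on $[0,\infty)$ and $|\gamma'|\le4/\kappa$. Put
\[
\varphi_n(t,z)=\frac\kappa4\Big|\gamma'\Big(\frac{z-\kappa t}{T_n}\Big)\Big|\in[0,1].
\]
Apply \eqref{lei} with the weight $\gamma((z-\kappa t)/T_n)$. The weighted energy tends to $0$ at $t=0$. At $t=T_n$ it is at least $\eps_0$ for large $n$. Hence
\[
\eps_0\le\frac4\kappa\cdot\frac1{T_n}\int_0^{T_n}\int_D\varphi_n(\kappa h-f)\,dx\,dt+o(1).
\]
The derivatives of $\varphi_n$ are $O(1/T_n)$, so we may average $\kappa h-f$ over a time $S$ at a cost $o(1)$. This gives
\begin{equation}\label{avg}
\eps_0\le\frac4\kappa\cdot\frac1{T_n}\int_0^{T_n}y_n(t)\,dt+o(1),\qquad
y_n(t)=\frac1S\int_0^S\!\!\int_D\varphi_n(t,z)(\kappa h-f)(t+s,x)\,dx\,ds .
\end{equation}

\noindent\textbf{Step 2. Resolution of the flux.}
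The functions $y_n$ are uniformly bounded. Along a subsequence, the law of $(\sigma(t),y_n(t))$, for $t$ uniform in $[T_n^{1/2},T_n]$, converges to a measure with first marginal $\mu$. Let $(\sigma,y)$ be a point of its support with $\sigma$ coherent. It is a subsequential limit of $(\sigma(t_n),y_n(t_n))$ with $t_n\to\infty$.

Apply Lemmas \ref{prof}, \ref{conf} and \ref{energy} at these times. The velocity resolves in $L^2\cap L^3$ on the whole space. The cross terms in $h$ and $f$ tend to zero in $L^1$, because the translations diverge. By \eqref{CZ}, we obtain
\[
y=\sum_j\varphi_j\big(\kappa E[\Omega_j]-\mathcal J_S(\Omega_j)\big)\le\Psi_S(\sigma):=\sum_j\big(\kappa E[\Omega_j]-\mathcal J_S(\Omega_j)\big)_+ .
\]
Here $\varphi_j=\lim_n\varphi_n(t_n,z_{j,n})\in[0,1]$ along a further subsequence, and the sums run over the admissible profiles of $\sigma$. We have $\sum_jE[\Omega_j]=E[q]$, and $\Psi_S$ is measurable by \eqref{palm}. Thus \eqref{avg} gives $\eps_0\le\frac4\kappa\int\Psi_S\,d\mu$.

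\medskip\noindent\textbf{Step 3. Conclusion of \eqref{escape}.}
Let $S\to\infty$. Lemma \ref{flux} and dominated convergence yield
\[
\eps_0\le\frac4\kappa\int\sum_jE[\Omega_j]\big(\kappa-|V_j|\big)_+d\mu\le4\int\sum_jE[\Omega_j]\,\mathbf 1_{\{|V_j|<\kappa\}}\,d\mu .
\]
The measure $\mu$ does not depend on $\kappa$, and every $|V_j|$ is positive by Proposition \ref{shape}(b). So the right side tends to $0$ as $\kappa\downarrow0$. This contradiction proves \eqref{escape}.

\medskip\noindent\textbf{Step 4. Limits of $\mathcal E_t$.}
Given any $t_n\to\infty$, take a profile decomposition of $\theta_{t_n}q$, and apply the first part of Lemma \ref{energy}. The integral of $|q(t)|$ over $\{|x|>At+\rho\}$ is at most that of $|q(0)|$ over $\{|x|>\rho\}$. Since the profiles are nonzero, $z_{j,n}/t_n$ is bounded for each $j$, and we may assume that it converges to some $\alpha_j$. The convergence in $L^2$ shows that $\mathcal E_{t_n}\to\sum_jE_j\delta_{\alpha_j\e}$ with $\sum_jE_j=E[q]$. Here $E_j$ is the limit of the energy of $U_j(0,\cdot-z_{j,n}\e)$ in $D$. By \eqref{escape}, the limit measure does not charge $\{z\le0\}$. Dropping the terms with $E_j=0$ completes the proof.\qed

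\section{Planar flows without sign or symmetry}\label{s6}

\begin{proof}[Proof of Theorem \ref{thm4}]
We may assume $\nu_n\le1$. Extend $q_n$ by its initial value to $t<0$. Its $L^1$ and $L^\infty$ norms do not increase, so $q_n\in\FF$. Since $\nu_n\to0$, Lemma \ref{vel}(a) shows that the hypothesis of Proposition \ref{select} holds. That proposition and \eqref{linf} give (a) and the first part of (b). Part (c) is Proposition \ref{shape}(a), with $M$ chosen large enough.

Suppose now that $\nu_n|I_n|\ge\eps$. The enstrophy identity gives
\[
2\nu_n\int_0^\infty\nrm{\nabla q_n}_{L^2}^2\,dt\le M^2 .
\]
So $\nrm{\nabla q_n(t)}_{L^2}>M/\eps$ only on a set of times of measure at most $\eps^2/(2\nu_n)\le\eps|I_n|/2$. Remove this set from $F_n$ before applying Proposition \ref{select}(b). Then $\nrm{\nabla q_n(t_n)}_{L^2}\le M/\eps$, and lower semicontinuity gives $\sum_j\nrm{\nabla\Omega_j(0)}_{L^2}^2\le M^2/\eps^2$. The remainder $r=r_{N,n}$ in \eqref{enst} thus satisfies
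\[
\nrm r_{L^1}\le2M,\qquad\limsup_{n\to\infty}\nrm{\nabla r}_{L^2}\le2M/\eps .
\]
Let $r_\ell$ be its mollification at scale $\ell$. Since $r=\operatorname{curl}u[r]$, we have $\nrm{r_\ell}_{L^\infty}\le C\ell^{-1}\nrm{u[r]}_{L^\infty}$. Therefore
\[
\nrm r_{L^2}\le C\ell\nrm{\nabla r}_{L^2}+C\big(\ell^{-1}\nrm r_{L^1}\nrm{u[r]}_{L^\infty}\big)^{1/2}.
\]
Letting $n\to\infty$, then $N\to J$, and then $\ell\to0$ proves \eqref{enst}.
\end{proof}

\begin{remark}
Suppose that the data in Theorem \ref{thm4} are of type (H) and of size at most $M$. The maximum principle and the conservation of impulse preserve these properties, so Lemma \ref{energy} applies. The vortices are then traveling, compactly supported dipoles, and they carry the energy $\lim_nE[q_n(t_n)]$. Since $E[q_n(t)]\ge E[q_n(0)]-\nu_ntM^2$, the family is nonempty when $\inf_nE[q_n(0)]>0$ and $I_n\subset[0,c/\nu_n]$ with $c$ small.
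\end{remark}

\end{document}
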